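\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{problem}[prop]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\BB}{\mathfrak{B}}\newcommand{\bb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\var}{var}

\begin{document}

\title[Density of positive Lyapunov exponents]{Density of positive Lyapunov exponents:\\ a dichotomy for semisimple groups}
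\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple matrix group. We prove that $G$-cocycles with a positive Lyapunov exponent are dense, over every non-periodic base and in every regularity class, if and only if $G$ has a factor of Hermitian type. In particular there are open sets of smooth $\SL(2,\C)$ and $\SL(3,\R)$ cocycles whose exponents all vanish. This answers a question of Avila.
\end{abstract}


\maketitle

\section{Introduction}

Vanishing Lyapunov exponents are usually regarded as a degeneracy, which a small perturbation of the cocycle should remove. Over random or hyperbolic bases this is well established for large classes of structure groups \cite{F}, \cite{V}, \cite{B+}. Here we determine the semisimple groups for which it holds over an arbitrary non-periodic base.

Consider a homeomorphism $f$ of a compact metric space $X$, preserving a probability measure $\mu$. Let $G\subset\SL(d,\R)$ be a closed connected subgroup with Lie algebra $\fg$. (Groups of complex matrices, such as $\SL(d,\C)$ or $\mathrm U(p,q)$, are viewed as real groups.) For $A\in C(X,G)$ we write $A_n(x)=A(f^{n-1}x)\cdots A(x)$ and
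\[
L(A)=\lim_{n\to\infty}\frac1n\int\ln\|A_n\|\,d\mu\ \geq 0 .
\]

We describe regularity classes as in \cite{A}. A topological space $\BB$, continuously included in $C(X,G)$, is called \emph{ample} if there is a dense subspace $\bb\subset C(X,\fg)$, carrying a vector space topology finer than the uniform one, such that $b\mapsto e^bA$ maps $\bb$ continuously into $\BB$ for each $A\in\BB$. The H\"older, smooth and analytic classes are ample. We say that $G$ has the \emph{density property} if $\{L>0\}$ is dense in $\BB$ for every $(X,f,\mu)$ such that no positive power of $f$ is the identity on $\supp\mu$, and every ample $\BB\subset C(X,G)$.

\begin{problem}\label{prob}
Which groups have the density property?
\end{problem}

Avila \cite{A} proved that $\SL(2,\R)$ does. Xu \cite{X} extended this to $\Sp(2d,\R)$, $\SU(d,d)$ and $\mathrm U(d,d)$. Avila asked about $\SL(2,\C)$ and $\SL(3,\R)$; the question is recorded as open in the introduction of \cite{WXZ}, and the case of $\SL(d,\R)$, $d>2$, also in \cite{B+}.

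We solve Problem \ref{prob} for all semisimple groups. A real simple Lie algebra is \emph{Hermitian} if its maximal compact subalgebras have non-zero center. These algebras are $\mathfrak{su}(p,q)$ with $p,q\ge1$, $\mathfrak{sp}(2d,\R)$, $\mathfrak{so}^*(2d)$ and $\mathfrak{so}(2,d)$ with $d\geq3$, $\mathfrak e_{6(-14)}$ and $\mathfrak e_{7(-25)}$.

\begin{thm}\label{main}
For semisimple $G$, the following are equivalent:
\begin{enumerate}
\item $G$ has the density property,
\item some simple ideal of $\fg$ is Hermitian,
\item the fundamental group of $G$ is infinite.
\end{enumerate}
\end{thm}

The positive half does not need semisimplicity. The following statement contains the theorems of Avila and Xu just quoted.

\begin{thm}\label{pos}
If $\fg$ has a Hermitian simple quotient, then $G$ has the density property.
\end{thm}

\subsection{Stably zero exponents}

The remaining semisimple groups include $\SL(d,\R)$ and $\SO_0(d,1)$ for $d\geq3$, and all complex semisimple groups. For them, density fails in a uniform way.

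\begin{thm}\label{neg}
Let $G$ be semisimple, with no Hermitian simple ideal in $\fg$. There exist an infinite, minimal, uniquely ergodic subshift $(X,f)$, a locally constant $A^0:X\to G$, and $c>0$ with the following property. For every $\alpha>0$, all $A$ in some neighborhood of $A^0$ in $C^\alpha(X,G)$ satisfy
\begin{equation}\label{poly}
\|A_n(x)\|\leq(2n)^c,\qquad x\in X,\quad n\geq1 .
\end{equation}
In particular $L=0$ on this neighborhood.
\end{thm}

The phenomenon also occurs on manifolds, and more regularity does not remove it.

\begin{thm}\label{torus}
Let $G$ be as in Theorem \ref{neg}. There exist a hyperbolic automorphism of $\R^2/\Z^2$, a non-atomic ergodic measure for it, and a real analytic $A^*:\R^2/\Z^2\to G$, such that $L$ vanishes on a $C^\alpha$ neighborhood of $A^*$ for every $0<\alpha\leq1$.
\end{thm}

Xu \cite{X} asked whether simple Lyapunov spectrum is dense for symplectic and Hermitian symplectic cocycles over general bases. Although these groups have the density property, the answer is negative in H\"older classes.

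\begin{thm}\label{simple}
Let $G=\Sp(2d,\R)$ with $d\geq3$, or $G=\mathrm{HSp}(2d)\simeq\mathrm U(d,d)$ with $d\geq2$. There is an infinite, minimal, uniquely ergodic subshift $X$ such that, for every $\alpha>0$, the $d$ largest of the $2d$ Lyapunov exponents coincide on a non-empty open subset of $C^\alpha(X,G)$.
\end{thm}

\subsection{Further comments}

By results of Kostant and Vinberg (see \cite{Vin}), the Hermitian algebras are the simple ones which contain a non-trivial invariant convex cone. We do not use this, but it explains the dichotomy. Perturbations inside such a cone accumulate along orbits. When there is no cone, a suitable sum of conjugates of any perturbation vanishes, and we build a base dynamics which produces this cancellation at every scale.

The proof of Theorem \ref{pos} has two steps. The first is Avila's regularization of the exponent by harmonic measure on a half-disk \cite{A}. Xu carried it out on Siegel domains, and we adapt it to any bounded symmetric domain. The second step shows that the regularized exponent is not identically zero. For this, \cite{A} and \cite{X} rely on Kotani theory. We show instead that the regularized exponent passes to the limit along perturbations which imitate independent noise, and then use Furstenberg's theory.

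The cancellation in Theorem \ref{neg} is borrowed from quantum control. Averaging an error over a group is known there as dynamical decoupling \cite{VKL}, and doing so recursively as concatenated decoupling \cite{KL}; related self-correcting words appear in \cite{BG}. Renormalizing a substitution cocycle by a word map is the familiar trace map method \cite{KKT}. What we need in addition is a single substitution which tolerates errors in all of its letters, even when the errors depend on the whole orbit.

Viana \cite{V} proved that positive exponents are open and dense among H\"older $\SL(d,\R)$ and $\SL(d,\C)$ cocycles over non-atomic ergodic hyperbolic measures with local product structure; see \cite{B+} for other groups. Theorem \ref{torus} shows that the product structure cannot be dropped. Our measure is supported on a Cantor set, and we make no claim about non-Hermitian groups over translations of tori or over smooth invariant measures.

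\subsection{Outline of the paper}

Section \ref{sec2} constructs the regularized exponent, and Section \ref{sec3} deduces Theorem \ref{pos}. Section \ref{sec4} gives the construction for Theorem \ref{neg}, which is independent of the previous sections, and completes the proof of Theorem \ref{main}. Theorems \ref{torus} and \ref{simple} are proved in Section \ref{sec5}.

\section{Regularization on bounded symmetric domains}\label{sec2}

Let $\fh$ be a Hermitian simple Lie algebra, with a fixed Euclidean norm. Let $H\subset\SL(\fh)$ and $H_\C$ be the connected adjoint groups of $\fh$ and $\fh_\C$. We write $e^u$ for $e^{\ad u}$.

\subsection{Contracting cocycles}

We use the Harish-Chandra realization of the symmetric space of $H$, together with Hermann's convexity theorem; see \cite[Chapter VIII]{H} and \cite{W}. The facts we need are the following. Let $\fh=\fk\oplus\fp$ be a Cartan decomposition. The center of $\fk$ contains an element $J$ such that $\fh_\C=\fp^+\oplus\fk_\C\oplus\fp^-$, with $\ad J$ acting on the summands as $i$, $0$, $-i$. Let $q=\dim\fp^-$, and let $o$ be the point $\fp^-$ of the Grassmannian of $q$-planes in $\fh_\C$. The map $Z\mapsto e^Z\cdot o$ identifies $\fp^+$ biholomorphically with an open subset of $H_\C\cdot o$. Under this identification, $D=H\cdot o$ is the open unit ball of a complex norm on $\fp^+$, and $e^{zJ}\cdot Z=e^{iz}Z$.

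Let $v_0$ span $\bigwedge^q\fp^-$, let $V\subset\bigwedge^q\fh_\C$ be the span of $H_\C v_0$, and put $v(Z)=e^Zv_0$. By the identity principle, the vectors $v(Z)$, $Z\in D$, span $V$. We write $\|g\|_V$ for the operator norm of $g\in H_\C$ on $V$, and $L_V(B)=L_V(\mu,B)$ for the Lyapunov exponent computed with this norm. Since $H_\C$ is semisimple, it acts on $V$ with determinant $1$, so $\|g\|_V\geq1$.

As $Jv_0\neq0$, the simple algebra $\fh$ embeds equivariantly in $\mathrm{End}(V)$. Hence for $g\in H$ we have $\|g\|\leq C\|g\|_V\|g^{-1}\|_V\leq C\|g\|_V^{\dim V}$. Also $\|g\|_V\leq C\|g\|^q$. Thus for $H$-valued cocycles
\begin{equation}\label{equiv}
L(B)>0\iff L_V(B)>0 .
\end{equation}

Let $\cS=\{g\in H_\C: g\cdot D\subset D\}$. For $g\in\cS$ and $Z\in D$, define $j(g,Z)\in\C\smallsetminus\{0\}$ and $\varphi(g)\in\R$ by
\[
g\,v(Z)=j(g,Z)\,v(g\cdot Z),\qquad\varphi(g)=\ln|j(g,0)| .
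\]
The same formula defines $j$ as a holomorphic function on the open set of all $(g,Z)$ with $g\cdot Z\in\fp^+$.

\begin{lemma}\label{finite}
For every compact $Q\subset D$ there is $C_Q$ with the following property. Let $B:X\to H_\C$ be a bounded Borel map with $B(x)\cdot D\subset Q$ for all $x$. Then, whatever the base $(X,f,\mu)$,
\[
\Big|L_V(B)-\frac1n\int\varphi(B_n)\,d\mu\Big|\leq\frac{C_Q}{n},\qquad n\geq1 .
\]
\end{lemma}

\begin{proof}
We may assume $0\in Q$. On $\overline D$, $\|v\|$ is bounded away from $0$ and $\infty$. So $\ln|j(g,Z)|=\ln\|g\,v(Z)\|+O(1)$, uniformly on $\cS\times D$. Hence there is $C_0$ such that, for every $g\in\cS$,
\[
Z\mapsto C_0+\ln\|g\|_V-\ln|j(g,Z)|
\]
is a positive pluriharmonic function on $D$. Fix points $Z_i\in D$ such that the $v(Z_i)$ form a basis of $V$. At one of the $Z_i$ this function is bounded by a constant independent of $g$. Harnack's inequality then gives $C$ such that
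\[
\big|\ln|j(g,Z)|-\ln\|g\|_V\big|\leq C,\qquad g\in\cS,\quad Z\in Q .
\]

Let $I_n=\int\varphi(B_n)\,d\mu$. The last estimate shows that $I_n/n\to L_V(B)$. Together with $j(gg',0)=j(g,g'\cdot0)j(g',0)$, it also gives $|I_{n+m}-I_n-I_m|\leq2C$. So $|I_{kn}-kI_n|\leq2Ck$. Divide by $kn$ and let $k\to\infty$.
\end{proof}

\begin{lemma}\label{cone}
The following holds for all sufficiently small $\eta>0$. If $u\in\fh$, $w\in\fh_\C$ and $0<y\leq\eta$ satisfy $|u|\leq\eta$ and $|w-iyJ|\leq\eta y$, then $e^{u+w}\cdot\overline D\subset D$.
\end{lemma}

\begin{proof}
The map $E(u,w,Z)=e^{-u}e^{u+w}\cdot Z$ is smooth and $\fp^+$-valued near $\{(0,0)\}\times\overline D$. We have $E(u,0,Z)=Z$ and $\partial_wE(0,0,Z)(iJ)=-Z$. By Taylor's formula, $E(u,w,Z)=(1-y)Z+O(\eta y)$ uniformly on $\overline D$. For small $\eta$ this point lies in the unit ball $D$, which is preserved by $e^u$.
\end{proof}

\subsection{The regularized exponent}\label{setup}

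Fix $\eta$ as in Lemma \ref{cone}, so small that $\exp:\fh\to H$ is a diffeomorphism on the ball of radius $2\eta$. Fix $A\in C(X,H)$, $b\in C(X,\fh)$ and $\epsilon>0$ with
\begin{equation}\label{small}
\|b-J\|\leq\eta/2,\qquad\epsilon\leq\eta/10,\qquad\epsilon(|J|+\eta)+4\epsilon^2\leq\eta,
\end{equation}
where functions carry the sup norm. For $z\in\C$ and bounded Borel $a:X\to\fh_\C$, let
\[
A^{z,a}=e^{zb+(\epsilon^2-z^2)a}A .
\]

Let $\Omega=\{|z|<\epsilon,\ \Im z>0\}$, $\Gamma=\{|z|=\epsilon,\ \Im z>0\}$ and $z_0=i\epsilon/2$. Let $\omega$ be the harmonic measure of $\Omega$ seen from $z_0$. Its density with respect to arc length is bounded, and is positive away from $\pm\epsilon$. Let $\omega^*=\delta_{z_0}-\omega|_\Gamma$, a signed measure on $\Gamma^*=\Gamma\cup\{z_0\}$. For $\fh$-valued $a$, define
\[
\Phi(\mu,a)=\int_{-\epsilon}^{\epsilon}L_V(\mu,A^{t,a})\,d\omega(t)\geq0 .
\]

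\begin{lemma}\label{contr}
Let $x\in X$, $\xi\in\fh_\C$, $|\xi|\leq2$. Assume that $z\in\Gamma^*$, or that $z\in\Omega$ and $\xi\in\fh$. Then $e^{zb(x)+(\epsilon^2-z^2)\xi}$ maps $\overline D$ into $D$.
\end{lemma}

\begin{proof}
Write $z=t+iy$. On $\Gamma$ we have $|\epsilon^2-z^2|=2\epsilon y$, and at $z_0$ we have $|\epsilon^2-z^2|=\frac52\epsilon y$. So for $z\in\Gamma^*$ we take $u=tb(x)$ and $w=iyb(x)+(\epsilon^2-z^2)\xi$. In the second case we take $u=tb(x)+(\epsilon^2-t^2+y^2)\xi$ and $w=iyb(x)-2ity\xi$. In both cases $|u|\leq\eta$ and $|w-iyJ|\leq(\eta/2+5\epsilon)y\leq\eta y$, so Lemma \ref{cone} applies.
\end{proof}

By compactness, in each case the images lie in a compact subset of $D$ which is independent of $x$ and $\xi$, and locally independent of $z$. Since $A(x)$ preserves $D$, Lemma \ref{finite} applies to $A^{z,a}$, with a constant that does not depend on $a$ or $\mu$.

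\begin{prop}\label{reg}
Let $a:X\to\fh$ be Borel with $\|a\|\leq2$. Then
\begin{equation}\label{poisson}
\Phi(\mu,a)=\int_{\Gamma^*}L_V(\mu,A^{z,a})\,d\omega^*(z).
\end{equation}
Moreover, if $\|a\|\leq1$, then:
\begin{enumerate}
\item $s\mapsto\Phi(\mu,sa)$ is real analytic on $(-2,2)$,
\item $\Phi(\mu,a_k)\to\Phi(\mu,a)$ whenever $\|a_k\|\leq1$ and $a_k\to a$ almost everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
The function $l(z)=L_V(A^{z,a})$ is the decreasing limit of the subharmonic functions $2^{-n}\int\ln\|A^{z,a}_{2^n}\|_V\,d\mu$. It is therefore subharmonic on $\C$, and it is locally bounded. On $\Omega$ the functions $\int\varphi(A_n^{z,a})\,d\mu$ are harmonic, so $l$ is harmonic there by Lemma \ref{finite}.

By the Riesz decomposition, near $\overline\Omega$ the function $l$ is the sum of a harmonic function and the logarithmic potential of a compactly supported measure which gives no mass to $\Omega$. The identity
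\[
\int\ln|z-\zeta|\,d\omega(z)=\ln|z_0-\zeta|
\]
holds for $\zeta\notin\overline\Omega$. It extends to $\zeta\in\partial\Omega$ by continuity, because $\omega$ has bounded density. By Fubini's Theorem $l(z_0)=\int l\,d\omega$, which is \eqref{poisson}.

Now let $\|a\|\le1$ and $z\in\Gamma^*$. The integral $\int\varphi(A_n^{z,sa})\,d\mu$ is harmonic in the complex variable $s$, $|s|<2$. In the situation of (2), $\int\varphi(A_n^{z,a_k})\,d\mu\to\int\varphi(A_n^{z,a})\,d\mu$. By Lemma \ref{finite} both properties pass to $L_V$. The exponents involved are uniformly bounded, so both properties survive integration against $\omega^*$.
\end{proof}

\section{Density in the Hermitian case}\label{sec3}

We keep the notation of Section \ref{sec2}, and assume that no positive power of $f$ is the identity on $\supp\mu$.

The first lemma is a version of Furstenberg's theorem \cite{F}. The operator norm argument, which allows different distributions, is known (see \cite{Vir}, \cite{G}), and we include it for completeness.

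\begin{lemma}\label{random}
Let $W$ be a relatively compact open neighborhood of the identity in $H$, let $m_W$ be normalized Haar measure on $W$, and let $0<c\leq1$. There is $\lambda>0$ such that
\[
\mathbb E\ln\|g_n\gamma_n\cdots g_1\gamma_1\|\geq\lambda n
\]
whenever the $\gamma_k\in H$ are fixed and the $g_k\in H$ are independent, with laws at least $c\,m_W$.
\end{lemma}

\begin{proof}
Consider the unitary representation $U(g)\psi=\psi\circ g^{-1}$ of $H$ on $L^2(\fh)$, and let $P=\int U(g)\,dm_W(g)$. We claim that $\|P\|<1$. Otherwise there are unit vectors $\psi_k$ with
\[
\iint\|U(g)\psi_k-U(g')\psi_k\|^2\,dm_W(g)\,dm_W(g')=2-2\|P\psi_k\|^2\to0 .
\]
Project the measures $|\psi_k(v)|^2dv$ to the projective space of $\fh$, and take a weak limit $\nu$. Then $g\nu=g'\nu$ for almost all, hence all, $g,g'\in W$. So $\nu$ is $H$-invariant. By Furstenberg's lemma \cite{F}, an unbounded subgroup of $\SL(\fh)$ with an invariant probability on projective space preserves a finite union of non-zero proper subspaces. Since $H$ is unbounded and connected, this contradicts the simplicity of $\fh$.

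It follows that $\|\mathbb E\,U(g_k\gamma_k)\|\leq\kappa=1-c+c\|P\|<1$. If $\psi$ is the normalized indicator of the unit ball, then $\langle U(g)\psi,\psi\rangle\geq\|g\|^{-\dim\fh}$ for every $g\in H$. By independence,
\[
\mathbb E\,\|g_n\gamma_n\cdots g_1\gamma_1\|^{-\dim\fh}\leq\kappa^n,
\]
and we conclude by Jensen's inequality.
\end{proof}

\begin{lemma}\label{nonzero}
There is a Borel map $a:X\to\fh$ with $\|a\|\leq1$ and $\Phi(\mu,a)>0$.
\end{lemma}

\begin{proof}
Suppose not. Let $X_n$ be the open invariant set of those $x$ for which $x,fx,\dots,f^nx$ are distinct. Since $f^{n!}$ is the identity outside $X_n$, we have $\mu(X_n)>0$. Let $\mu_n$ be the normalized restriction of $\mu$ to $X_n$. Then $0\le L_V(\mu_n,\cdot)\leq L_V(\mu,\cdot)/\mu(X_n)$, so
\begin{equation}\label{zero}
\Phi(\mu_n,a)=0\quad\text{for all $n$ and all Borel $a$ with }\|a\|\leq1 .
\end{equation}
Below, $n\to\infty$ along a subsequence on which $\mu_n$ converges weakly to an invariant probability $\nu$.

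Let $Y$ be the closed unit ball of $\fh$, with normalized Lebesgue measure $m$. On $X\times Y^\Z$ consider the product of $f$ and the shift, the measure $\nu\times m^\Z$, and the cocycles
\[
\hat A^z(x,\xi)=e^{zb(x)+(\epsilon^2-z^2)\xi_0}A(x).
\]
This is an instance of the setting of Section \ref{setup}, with $a(x,\xi)=\xi_0$.

Fix $t\in(-\epsilon,\epsilon)$. The map $\xi_0\mapsto e^{tb(x)+(\epsilon^2-t^2)\xi_0}e^{-tb(x)}$ is a local diffeomorphism taking $0$ to the identity. By compactness of $X$, the image of $m$ under this map is at least $c\,m_W$, for some $c$ and $W$ independent of $x$. Applying Lemma \ref{random} along each orbit of $f$, and then \eqref{equiv}, we get $L_V(\hat A^t)>0$. By \eqref{poisson},
\begin{equation}\label{noisy}
\int_{\Gamma^*}L_V(\hat A^z)\,d\omega^*(z)>0 .
\end{equation}

We now imitate the noise by functions on $X$. Choose a finite Borel partition of $X$ with such small atoms that $x,fx,\dots,f^nx$ lie in distinct atoms for all $x$ in a set of $\mu_n$-measure at least $1-1/n$. Let $a_n$ be the random function which is constant on atoms, with independent values of law $m$. For $x$ in that set and $k\leq n$, the products $A^{z,a_n}_k(x)$ and $\hat A^z_k(x,\cdot)$ have the same law. For fixed $z\in\Gamma^*$ and $k$, the function $\varphi(\hat A_k^z)$ is continuous, and $\varphi(A_k^{z,a_n})$ is uniformly bounded. Hence
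\[
\lim_{n\to\infty}\mathbb E\int\varphi(A_k^{z,a_n})\,d\mu_n=\int\varphi(\hat A^z_k)\,d(\nu\times m^\Z).
\]
The constant of Lemma \ref{finite} is the same for all these cocycles. Dividing by $k$ and letting $k\to\infty$, we obtain
\[
\lim_{n\to\infty}\mathbb E\,L_V(\mu_n,A^{z,a_n})=L_V(\hat A^z),\qquad z\in\Gamma^* .
\]
By \eqref{poisson} and bounded convergence, $\mathbb E\,\Phi(\mu_n,a_n)$ tends to the positive number \eqref{noisy}. This contradicts \eqref{zero}.
\end{proof}

\subsection{Proof of Theorem \ref{pos}}

Let $\pi:\fg\to\fh$ be a Hermitian simple quotient. The adjoint action of $G$ on $\fg/\ker\pi$ gives a homomorphism $\Pi:G\to H$ with $\Pi(e^u)=e^{\pi u}$ and $\|\Pi(g)\|\leq C\|g\|\|g^{-1}\|\leq C\|g\|^d$. So $L(\Pi B)>0$ implies $L(B)>0$. Notice also that $\pi\bb$ is dense in $C(X,\fh)$.

Let $A\in\BB$ and let $\mathcal N$ be a neighborhood of $A$. Choose a balanced neighborhood $\mathcal U$ of $0$ in $\bb$ such that $e^uA\in\mathcal N$ for all $u\in\mathcal U+\mathcal U$. Choose $b\in\bb$ and then $\epsilon>0$ so that $\pi b$ and $\epsilon$ satisfy \eqref{small} and $\epsilon b\in\mathcal U$. Let $\Phi$ be the functional associated with $\Pi A$, $\pi b$ and $\epsilon$.

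By Lusin's Theorem and the density of $\pi\bb$, the function given by Lemma \ref{nonzero} is an almost everywhere limit of elements of $\pi\bb$ of norm at most $1$. By Proposition \ref{reg}(2), there is $a\in\bb$ with $\|\pi a\|\leq1$ and $\Phi(\mu,\pi a)>0$. By Proposition \ref{reg}(1), $\Phi(\mu,s\pi a)>0$ for all small $s>0$. Take such an $s$ with $s\epsilon^2a\in\mathcal U$. By the definition of $\Phi$ and \eqref{equiv}, for some $t\in(-\epsilon,\epsilon)$ the cocycle
\[
e^{tb+s(\epsilon^2-t^2)a}A\in\mathcal N
\]
has a positive exponent. \qed

\section{Stably zero exponents in the non-Hermitian case}\label{sec4}

Let $G$ be semisimple, let $\fg=\fk\oplus\fp$ be a Cartan decomposition, and let $K$ be the corresponding maximal compact subgroup, which is connected. The center of $\fk$ is the sum of the centers of its intersections with the simple ideals of $\fg$. Thus it is zero exactly when no simple ideal is Hermitian. We assume this until the end of the proof of Theorem \ref{neg}.

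The hypothesis is used only through the next lemma, which is an instance of the existence of averaging sets \cite{SZ}.

\begin{lemma}\label{design}
There are $N\geq3$ and $p_0=1,p_1,\dots,p_{N-1}\in K$ such that $\sum_{j=0}^{N-1}\Ad(p_j)=0$ in $\mathrm{End}(\fg)$.
\end{lemma}

\begin{proof}
Let $v\in\fg$ be fixed by $K$. Its component in $\fk$ is central in $\fk$, so $v\in\fp$. Then $[v,\fp]\subset\fk$ is orthogonal to $\fk$ for the Killing form, so it vanishes. Thus $v$ is central in $\fg$, and $v=0$. It follows that $\int_K\Ad(k)\,dk=0$.

Let $E$ be the linear span of $\Ad(K)$. By the above, every non-zero linear functional on $E$ takes both signs on $\Ad(K)$. This has two consequences. First, the convex cone generated by $\Ad(K)$ is $E$. Second, the tangent spaces of the connected manifold $\Ad(K)$ span $E$.

By the second one, for some $m$ the map $(k_1,\dots,k_m)\mapsto\sum\Ad(k_i)$ is a submersion at some point. Its image then contains a ball of $E$, with center $w$ and radius $r>0$. So sums of $nm$ elements of $\Ad(K)$ cover the ball with center $nw$ and radius $nr$. By the first consequence, $-w$ is a finite sum $\sum c_i\Ad(q_i)$ with $c_i\geq0$ and $q_i\in K$. For large $n$, the last ball contains $-\sum\lfloor nc_i\rfloor\Ad(q_i)$. Hence some non-empty sum of elements of $\Ad(K)$ vanishes. We get $p_0=1$ by a translation, and $N\geq3$ by repeating the list.
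\end{proof}

\begin{rem}
For $\SL(2,\C)$ one can take the unit quaternions $1,i,j,k\in\SU(2)$. For $\SL(3,\R)$ one can take the twelve rotations of a regular tetrahedron.
\end{rem}

\subsection{The substitution}

In the alphabet $\{1,\dots,N\}$, consider the word $R=R_0=12\cdots N$ and its cyclic permutations $R_j=(j+1)\cdots N\,1\cdots j$, $1\leq j<N$. Let $R'=R_1\cdots R_{N-1}$ and $T=RR'$. Define a substitution by
\[
\sigma(j)=T\,j\,T\quad(1\leq j<N),\qquad\sigma(N)=T\,N\,R'\,T .
\]
Let $X\subset\{1,\dots,N\}^\Z$ consist of the sequences all of whose finite subwords occur in some $\sigma^k(1)$. Let $f$ be the left shift. The distance between distinct points $x,y$ is $2^{-\min\{|i|:\,x_i\neq y_i\}}$.

Each $\sigma(j)$ contains every letter, so $\sigma$ is primitive. Hence $(X,f)$ is minimal and uniquely ergodic, and all the words $\sigma^k(j)$ occur in it \cite[Chapter 5]{Q}. By induction, there are words $u_k,v_k$ with $\sigma^k(1)=u_k1v_k$, $\sigma^k(2)=u_k2v_k$ and $|u_k|\to\infty$. So arbitrarily long words have two different continuations. Therefore $X$ is not a periodic orbit, and is infinite.

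We let $\sigma$ act on $X$ letter by letter, with the word $\sigma(y_0)$ starting at position $0$ of $\sigma(y)$. Then $f^{|\sigma(y_0)|}\sigma(y)=\sigma(fy)$. The points $f^i\sigma(y)$, with $y\in X$ and $0\leq i<|\sigma(y_0)|$, form a closed invariant set. By minimality, every point of $X$ has this form.

\subsection{The word map}

For $g=(g_1,\dots,g_N)\in G^N$ and a word $w=w_1\cdots w_n$, let $g[w]=g_{w_n}\cdots g_{w_1}$. Write $|g-g'|=\max_j\|g_j-g'_j\|$, and define
\[
F(g)=\big(g[\sigma(1)],\dots,g[\sigma(N)]\big),\qquad\Delta(g)=\|g[R]-1\| .
\]
Set $p_N=1$ and $\gamma_j=p_jp_{j-1}^{-1}$. Then $\gamma=(\gamma_1,\dots,\gamma_N)$ satisfies $\gamma[1\cdots j]=p_j$ and $\Delta(\gamma)=0$. The key point is that, near $\gamma$, the set $\{\Delta=0\}$ is an attracting manifold of fixed points of $F$.

\begin{lemma}\label{attract}
There are $0<\rho\leq1$ and $C>0$ such that $|g-\gamma|\leq\rho$ implies
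\[
\Delta(F(g))\leq\tfrac12\Delta(g),\qquad|F(g)-g|\leq C\Delta(g).
\]
\end{lemma}

\begin{proof}
The implied constants below are independent of the small number $\rho$. Let $\Delta=\Delta(g)=O(\rho)$. Write $r=g[R]=e^u$, with $u\in\fg$ and $\|u\|=O(\Delta)$. Let $P_0=1$ and $P_j=g[1\cdots j]=p_j+O(\rho)$. Then $g[R_j]=P_jrP_j^{-1}$. By Lemma \ref{design}, $\tau=g[T]$ satisfies
\[
\tau=1+\sum_{j=0}^{N-1}\Ad(P_j)u+O(\Delta^2)=1+O(\rho\Delta).
\]
Since $g[R']=\tau r^{-1}$, we have
\[
F(g)_j=\tau g_j\tau\quad(j<N),\qquad F(g)_N=\tau^2r^{-1}g_N\tau .
\]
This gives the second inequality. It also gives
\[
F(g)[R]=\tau^2r^{-1}g_N\,\tau^2g_{N-1}\cdots\tau^2g_1\,\tau=r^{-1}g_N\cdots g_1+O(\rho\Delta)=1+O(\rho\Delta),
\]
which is the first inequality once $\rho$ is small.
\end{proof}

\begin{lemma}\label{pseudo}
There is $C_1\geq1$ with the following property. Let $g^0,\dots,g^k\in G^N$ satisfy $|g^i-\gamma|\leq\rho$ for $i<k$. Put $e_0=|g^0-\gamma|$ and $e_i=|g^i-F(g^{i-1})|$ for $1\le i\le k$. Then
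\[
|g^k-\gamma|\leq C_1(e_0+\dots+e_k).
\]
\end{lemma}

\begin{proof}
The function $\Delta$ is Lipschitz on bounded sets. So if $k\ge1$, then $\Delta(g^0)\leq C'e_0$, and $\Delta(g^i)\leq\frac12\Delta(g^{i-1})+C'e_i$ for $1\le i<k$, with $C'$ fixed. Summing, $\sum_{i<k}\Delta(g^i)\leq2C'\sum_{i<k}e_i$. Now add up the inequalities $|g^i-g^{i-1}|\leq e_i+C\Delta(g^{i-1})$, $1\leq i\leq k$.
\end{proof}

\subsection{Renormalization}

Let $A^0(x)=\gamma_{x_0}$. For $A\in C(X,G)$ and $n\geq0$, define
\[
\var_n(A)=\sup\{\|A(x)-A(y)\|:\ x_i=y_i\text{ for }|i|\leq n\},
\]
and define the renormalized cocycle $\cR A\in C(X,G)$ by
\[
(\cR A)(y)=A_{|\sigma(y_0)|}(\sigma(y)).
\]
Fix points $x^j\in X$ with $x^j_0=j$, and put $g(A)=(A(x^1),\dots,A(x^N))$. Let
\[
\ell=\max_j|\sigma(j)|,\qquad M=2+\max_j\|\gamma_j\|,\qquad C_2=\ell M^{\ell-1}.
\]

\begin{lemma}\label{var}
If $\sup\|A\|\leq M$, then
\[
\var_n(\cR A)\leq C_2\var_{2n+1}(A),\qquad|g(\cR A)-F(g(A))|\leq C_2\var_0(A).
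\]
\end{lemma}

\begin{proof}
Consider two products of at most $\ell$ matrices of norm at most $M$. If corresponding factors differ by at most $\delta$, the products differ by at most $C_2\delta$. This gives the second inequality.

Suppose that $y_i=y'_i$ for $|i|\leq n$. Every word $\sigma(j)$ has length at least $2$, and begins and ends with $T$. Hence $\sigma(y)$ and $\sigma(y')$ agree on the block $\sigma(y_0)$ and on at least $2n+1$ further positions on each side of it. So corresponding factors of $\cR A(y)$ and $\cR A(y')$ differ by at most $\var_{2n+1}(A)$.
\end{proof}

\begin{prop}\label{stable}
Let $\delta_0=\rho/(C_1C_2)$. If $A\in C(X,G)$ satisfies
\begin{equation}\label{cond}
\sup\|A-A^0\|+\sum_{k\geq0}C_2^k\var_{2^k-1}(A)<\delta_0,
\end{equation}
then \eqref{poly} holds with $c=2\ell\log_2M$.
\end{prop}

\begin{proof}
Let $g^k=g(\cR^kA)$. We first prove by induction that
\begin{equation}\label{ind}
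|g^k-\gamma|\leq\rho\quad\text{and}\quad\sup\|\cR^kA\|\leq M
\end{equation}
for all $k\geq0$. Assume this for all indices smaller than $k$. Iterating the first inequality of Lemma \ref{var} gives
\[
\var_0(\cR^iA)\leq C_2^i\var_{2^i-1}(A),\qquad0\leq i\leq k .
\]
By the second one, the errors in Lemma \ref{pseudo} satisfy $e_i\leq C_2\var_0(\cR^{i-1}A)$ for $1\leq i\leq k$. Also $e_0\le\sup\|A-A^0\|$. So $e_0+\dots+e_k\leq C_2\delta_0$, and $|g^k-\gamma|\leq\rho$. Moreover
\[
\sup\|\cR^kA\|\leq\max_j\|\gamma_j\|+\rho+\var_0(\cR^kA)\leq M .
\]
This proves \eqref{ind}.

Let $S_n(B)=\max\{\|B_m(x)\|:x\in X,\ 0\leq m\leq n\}$, so that $S_0(B)=1$. Every point of $X$ is a shift of some $\sigma(y)$, $y\in X$. So an orbit segment of length at most $n$ consists of at most $n/2$ consecutive complete blocks $\sigma(y_i)$, and of fewer than $\ell$ letters at each end. The product of $B$ along the complete blocks is an iterate of $\cR B$. Therefore
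\[
S_n(B)\leq M^{2\ell}S_{\lfloor n/2\rfloor}(\cR B)\quad\text{whenever }\sup\|B\|\leq M .
\]
By \eqref{ind} we may apply this $\lfloor\log_2n\rfloor+1$ times, starting from $B=A$. We get $S_n(A)\leq M^{2\ell\log_2(2n)}=(2n)^c$.
\end{proof}

\subsection{Proof of Theorem \ref{neg}}

Since $A^0$ depends only on $x_0$, we have
\[
\var_n(A)=\var_n(A-A^0)\leq2^{-\alpha n}\|A-A^0\|_{C^\alpha}.
\]
The series $\sum_kC_2^k2^{-\alpha(2^k-1)}$ converges for every $\alpha>0$. So the left side of \eqref{cond} is a norm of $A-A^0$ which is continuous on every $C^\alpha$. Thus \eqref{cond} defines an open neighborhood of $A^0$ in $C^\alpha(X,G)$, on which Proposition \ref{stable} applies. \qed

\subsection{Proof of Theorem \ref{main}}

A connected semisimple matrix group $G$ retracts onto $K$. The compact connected group $K$ has infinite fundamental group if and only if $\fk$ has non-zero center. So (2) and (3) are equivalent. By Theorem \ref{pos}, (2) implies (1).

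If (2) fails, consider the subshift of Theorem \ref{neg}. Its invariant measure has full support, it has no periodic points, and $C^\alpha(X,G)$ is ample with $\bb=C^\alpha(X,\fg)$. So (1) fails. \qed

\section{Smooth bases and multiple exponents}\label{sec5}

\subsection{Proof of Theorem \ref{torus}}

A hyperbolic automorphism of $\R^2/\Z^2$ has transverse homoclinic points. By Smale's horseshoe theorem, some power $f'$ of it has a compact invariant set on which it is conjugate to the full shift on $N$ symbols. Restricting the conjugacy, we get an embedding $\iota:X\to\R^2/\Z^2$ with $\iota\circ f=f'\circ\iota$. Two points whose $f'$-orbits stay close at all times $|i|\leq n$ are exponentially close in $n$. So $\iota$ is $\beta$-H\"older for some $\beta>0$. The image under $\iota$ of the invariant measure of $X$ is ergodic and non-atomic.

Since $K$ is compact and connected, we can write $\gamma_j=e^{u_j}$ with $u_j\in\fk$. The compact sets $\iota(\{x_0=j\})$ are disjoint. Choose smooth functions $\chi_j$ equal to $1$ on the $j$-th of them and to $0$ on the others. Then $\exp(\sum\chi_ju_j)\circ\iota=A^0$. Replace each $\chi_j$ by a $C^1$-close trigonometric polynomial. We obtain a real analytic $A^*$ such that $A^*\circ\iota$ is $C^\beta$-close to $A^0$, and hence satisfies \eqref{cond}.

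If $A$ is $C^\alpha$-close to $A^*$, then $A\circ\iota$ is $C^{\alpha\beta}$-close to $A^*\circ\iota$. So it still satisfies \eqref{cond}, and $L(A)=0$ by Proposition \ref{stable}. \qed

\subsection{Proof of Theorem \ref{simple}}

Let $\mathbb F=\R$ in the symplectic case and $\mathbb F=\C$ in the Hermitian symplectic case. Thus $G$ consists of the $2d\times2d$ matrices $g$ over $\mathbb F$ with
\[
g^*\begin{pmatrix}0&I\\-I&0\end{pmatrix}g=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.
\]
By the assumption on $d$, the group $\SL(d,\mathbb F)$ has finite fundamental group. Let $X$ and $A^0$ be constructed from it as in Section \ref{sec4}, with $K=\SO(d)$ or $\SU(d)$. For $\lambda>1$, the cocycle $B^0=\mathrm{diag}(\lambda A^0,\lambda^{-1}A^0)$ takes values in $G$.

Let $B$ be a $C^\alpha$ matrix function with $d\times d$ blocks $B_{ij}$. The graph of a $d\times d$ matrix function $m$ is $B$-invariant when
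\[
(m\circ f)(B_{11}+B_{12}m)-B_{21}-B_{22}m=0 .
\]
The left side is a smooth function of $(B,m)$ in the $C^\alpha$ norms, and vanishes at $(B^0,0)$. Its partial derivative in $m$ at this point is
\[
m\mapsto\lambda(m\circ f)A^0-\lambda^{-1}A^0m .
\]
Since $m\mapsto(m\circ f)A^0$ is an isomorphism, we can fix $\lambda$ so large that this derivative is invertible. By the Implicit Function Theorem, every $B$ near $B^0$ has an invariant graph, with $m\to0$ in $C^\alpha$ as $B\to B^0$.

Such a $B$ is conjugate to a block triangular cocycle with diagonal blocks $B_{11}+B_{12}m$ and $B_{22}-(m\circ f)B_{12}$. The second block has norm less than $1$, so its exponents are negative. Taking the principal $d$-th root of the determinant, we write the first block as $\theta A$. Here $\theta$ is a scalar function close to $\lambda$, and $A$ is close to $A^0$ in $C^\alpha(X,\SL(d,\mathbb F))$. By Theorem \ref{neg}, all exponents of $A$ vanish. So the $d$ largest exponents of $B$ all equal $\int\ln|\theta|\,d\mu$. \qed

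\end{document}
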